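\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Embedded minimal surfaces]{Existence of infinitely many embedded minimal surfaces in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension at least seven contains infinitely many closed embedded minimal surfaces, and that such surfaces can be chosen to equidistribute. The metric is arbitrary. We first join a large number of small spheres by necks along a random graph. Since the metric is fixed, transversality cannot remove the self-intersections of the resulting minimal surface. We remove them by inserting further necks at random. The main point is a lower bound for the spreading of Green's functions of the Jacobi operator, which shows that these discrete choices act like continuous parameters over a long range of scales.
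\end{abstract}
\maketitle

\section{Introduction}

Closed minimal surfaces are the two-dimensional analogues of closed geodesics. Yau \cite{Yau} conjectured that every closed Riemannian three-manifold contains infinitely many of them. Song \cite{Song} proved this, with embedded surfaces, building on the min-max theory of Almgren, Pitts \cite{Pitts} and Marques--Neves \cite{MN}. For generic metrics these surfaces are dense \cite{IMN} and equidistribute \cite{MNS}.

Much less is known in higher codimension, where min-max varifolds lack a comparable regularity theory. Harmonic maps and related methods give branched immersions; see Sacks--Uhlenbeck \cite{SU}, Schoen--Yau \cite{SY} and Pigati--Rivi\`ere \cite{PR}. Cheng and Zhou \cite{CZ} found a closed branched minimal surface in every closed manifold of dimension four or five. The result closest to ours is due to Nguyen \cite{Ng}. In every dimension $n\ge4$ he obtains two closed branched minimal surfaces for each metric. For generic metrics he obtains infinitely many, with dense union, and these are embedded if $n\ge5$.

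In the generic results, embeddedness comes from perturbing the metric, as in \cite{Moore,White}. For a fixed metric a minimal surface is usually rigid, so nothing can be perturbed to remove a double point. Our main result is that embedded minimal surfaces are abundant nevertheless.

\begin{thm}\label{main}
Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge7$. Then there are smooth closed embedded minimal surfaces $\Sigma_i\subset M$, possibly disconnected, such that
\[
\frac1{{\rm area}(\Sigma_i)}\int_{\Sigma_i}f\longrightarrow\frac1{{\rm vol}(M)}\int_Mf\qquad\text{for all }f\in C^0(M).
\]
The least area and the least genus of a component of $\Sigma_i$ tend to infinity.
\end{thm}

\begin{rmk}
General position suggests that $n\ge5$ should suffice. Our proof does not reach $n=5,6$. The assumption $n\ge7$ is needed for the final count \eqref{count}.
\end{rmk}

\begin{cor}
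Every closed Riemannian manifold of dimension at least seven contains infinitely many closed connected embedded minimal surfaces, and their union is dense.
\end{cor}

The proof uses several known ideas. Joining spheres by necks under a balancing condition goes back to Kapouleas \cite{Kap}, and we match Cauchy data as in Mazzeo--Pacard \cite{MP}. The necks are the annuli of Hoffman--Osserman \cite{HO}. Closing up equidistributed pieces by a matching is an idea of Kahn--Markovic \cite{KM}. The combination of unique continuation with random two-valued parameters comes from the theory of Anderson localization \cite{BK,DS}.

In Section 2 we describe the necks and a stationary family of spheres. In Section 3 we match the spheres and construct an immersed minimal surface. In Section 4 we remove its self-intersections and prove Theorem \ref{main}. Two lemmas on the random matching are proved in the Appendix.

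\section{Preliminaries}

We identify nearby tangent spaces by parallel transport. The \emph{mean curvature measure} of a closed piecewise smooth surface is minus its first variation. It consists of the mean curvature on the pieces and the jumps of the conormal along the edges.

Our small parameter is $\la$. We put
\[
L=\log(1/\la),\qquad h=\la L,\qquad \ell=c_0\sqrt\la,
\]
with a small constant $c_0$. Let $m\approx\sqrt L$ be an integer and $P\approx\la^{-B}$ an even integer. We fix a small $\gamma=\gamma(n)>0$ and then a large $B=B(n)$. We write $a\lesssim b$ for $a\le\la^{-o(1)}b$ as $\la\to0$, and $O(\cdot)$ has the same meaning. The letters $c,C$ denote constants independent of $\la$. Exponents in expressions $\la^{\pm C}$ are also independent of $B$. An event has \emph{overwhelming probability} if it fails with probability less than every power of $\la$.

\subsection{The necks}
Fix a small compact connected domain $\mathcal U$ with smooth boundary in the space of pairs of $2$-planes in $\mathbb R^n$. We take it invariant under $O(n)$ and under exchange of the planes, and such that both principal angles are close to $\pi/6$. For $(\Pi_-,\Pi_+)$ near $\mathcal U$, let $V=(\Pi_-+\Pi_+)^\perp$, and let $P_V$ be the projection onto $V$.

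Choose $a_\pm=e^\pm_1\mp ie^\pm_2$, where $e_1^\pm,e_2^\pm$ are principal bases of the planes, so that $a_+\cdot a_->0$. For $0\ne F\in V$ the map
\begin{equation}\label{neck}
\zeta\mapsto t\,{\rm Re}(a_+\zeta+a_-\zeta^{-1})+\frac F{2\pi}\log|\zeta|,\qquad 8\pi^2t^2\,a_+\cdot a_-=|F|^2,
\end{equation}
is a conformal harmonic embedding of $\mathbb C^*$. Its ends are the graphs of $\pm\frac F{2\pi}\log(r/t)$ over $\Pi_\pm$, up to an error $Ct^2/r$.

\begin{lem}\label{jacobi}
The surface \eqref{neck} has no nonzero decaying Jacobi field. Hence, for $0<\alpha<1$, its Jacobi operator maps the weighted H\"older space of growth $r^\alpha$ onto that of growth $r^{\alpha-2}$.
\end{lem}

\begin{proof}
A decaying Jacobi field changes the conformal structure by a Beltrami coefficient bounded by $Cr^{-2}$. Solving a $\bar\partial$-equation on the sphere, we cancel this change by a tangential field $s(\zeta)\zeta\partial_\zeta$ with $s$ continuous at $0$ and $\infty$. The sum of the two fields is harmonic, so it equals
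\[
y+y'\log|\zeta|+t\,{\rm Re}(s_+a_+\zeta+s_-a_-\zeta^{-1}).
\]
Conformality gives $y'\in V$ and $F\cdot y'=2\pi t^2(s_++s_-)\,a_+\cdot a_-$. Decay forces $y'=0$, so the field is tangential up to a constant vector. That vector lies in $\Pi_-\cap\Pi_+=0$. The second statement follows by Fredholm duality.
\end{proof}

Consider two curves given in normal coordinates by $\theta\mapsto\ell A_\pm\theta+u_\pm(\theta)$, $\theta\in S^1$. Here $A_\pm$ are close to linear isometries onto a pair of planes in $\mathcal U$, and $\|u_\pm\|_{C^{k,1/2}}\lesssim\la$ for a fixed $k\ge2$. The curves bound nearly flat minimal discs $D_\pm$. Let $\beta_\pm$ be the harmonic measures of their centres. Let $d$ be the shortest vector from the affine tangent plane at the centre of $D_-$ to that at the centre of $D_+$. Define $F=\mathsf F(d)$ as the small solution of
\begin{equation}\label{law}
d=\frac F\pi\log\frac{\varrho\ell}{|F|}.
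\end{equation}
Here $\varrho\ell$ is $|F|/t$ times the geometric mean of the conformal radii of the two ellipses $\ell A_\pm S^1$. So $\varrho$ is a smooth function of $A_\pm$.

\begin{lem}\label{fill}
If $|d|\ge\la^{21/20}$, the two curves bound an embedded minimal annulus which depends smoothly on them and has the following properties.

(a) Replacing the discs by the annulus adds $\mp F\beta_\pm+E_\pm$ to the mean curvature measure on $\partial D_\pm$. The density $E_\pm/d\theta$ is $O(\la^{6/5})$ in $C^{k-1,1/2}$. So is its derivative when $A_\pm$, $u_\pm/\la$ and the base point vary at unit speed.

(b) The derivative of a point of the annulus with respect to $u_\pm$ is integration against measures of total variation at most $C$, up to a functional of norm $O(\la^{1/5})$. The second derivative is $O(1/|F|)$.
\end{lem}

\begin{proof}
Rescale so that $\ell=1$, and put $\tau=\sqrt\la$. The discs have curvature $O(\tau)$, and $\tau^{1.1}\lesssim t\lesssim\tau$. Place the neck \eqref{neck} on the common perpendicular of the two tangent planes. For $r\ge\sqrt t$ use instead the graphs of $\mp FG_\pm$ over $D_\pm$, where $G_\pm$ is the Dirichlet Green's function with pole at the foot of the perpendicular. By \eqref{law} the constant and logarithmic terms agree. After interpolation we have $r^2|H|\lesssim\tau^{3/2}$.

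The Dirichlet problem for the Jacobi operator has an inverse of norm $O(1)$, from the norm $\sup r^2|f|$ to the norm $\sup\sum r^i|\nabla^iu|$, with the corresponding H\"older seminorms. To see this, first solve on the complete neck by Lemma \ref{jacobi}, losing $t^{-\alpha}$ for any $\alpha>0$. Next correct the two boundary means by translations and variations of $F$. These form a space of dimension $n+(n-4)=2(n-2)$, and they realize all pairs of means because \eqref{law} has invertible derivative. Finally, correct the other Fourier modes by harmonic functions on the discs, cut off at $r=Ct$. The error is a positive power of $\tau$, so a Neumann series applies.

Since $\tau^{3/2}/t\lesssim\tau^{2/5}$, the contraction principle gives an exact solution with a correction $O(\tau^{3/2})$. The construction is smooth in $A_\pm$ at scale $1$ and in $u_\pm$ at scale $t$. This gives (a). The same three steps describe the linearized solution and give (b).
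\end{proof}

\subsection{A stationary family of spheres}
For a $3$-plane $E\subset T_xM$, a radius $R>0$ and a diffeomorphism $\Phi$, let $\sigma_E(p)=\Phi(\exp_x(Rp))$, where $p$ runs over the unit sphere of $E$.

\begin{lem}\label{stat}
There are a smooth probability measure $\mu$ on ${\rm Gr}_3(TM)$, a radius $R$ and a diffeomorphism $\Phi$ with the following property. The functional $\Psi\mapsto\int{\rm area}(\Psi\circ\sigma_E)\,d\mu$ on diffeomorphisms is stationary at the identity, and its Hessian $\mathcal A$ is an elliptic operator whose kernel is the space of Killing fields. We may take $\mu$ arbitrarily close to the uniform measure, $R$ arbitrarily small and $\Phi$ arbitrarily close to the identity.
\end{lem}

\begin{proof}
After division by $R^2$, the functional is the mass of the image of a varifold with a smooth positive density on ${\rm Gr}_2(TM)$. This density is smooth in $R$ up to $R=0$. The symbol of $\mathcal A$ is the average of $|\xi^\top|^2|X^\perp|^2$ over the planes, so $\mathcal A$ is elliptic. The first variation always annihilates Killing fields. By the implicit function theorem it therefore suffices to treat $R=0$ and $\Phi={\rm id}$.

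Consider densities $1+\psi$ with $\psi$ small and fibrewise orthogonal to the affine functions of the projection onto $E$. All of them are stationary. Choose one for which $\dim\ker\mathcal A$ is minimal. By first order perturbation theory, the derivative of $\mathcal A$ in any such direction $\psi$ vanishes as a form on $\ker\mathcal A$. For $S=\frac12\mathcal L_Xg$ this derivative is $\int\psi\,b_S$, where $b_S(E)$ is the mean of $({\rm tr}_\Pi S)^2-2\big|S|_\Pi\big|^2$ over $\Pi\subset E$. So $b_S$ is affine if $X\in\ker\mathcal A$.

Diagonalize $S$ and let $E={\rm span}(\cos\theta\,e_1+\sin\theta\,e_2,e_3,e_4)$. Then $b_S$ is a quadratic polynomial in $S_{11}\cos^2\theta+S_{22}\sin^2\theta$ with negative leading coefficient. It is affine only if $S_{11}=S_{22}$. Thus $S=fg$. For such $X$, the field $\mathcal AX$ is a nonzero multiple of $\nabla f$. Hence $f$ is constant, and $\int{\rm div}X=0$ gives $f=0$.
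\end{proof}

Let $\cI$ be the manifold of pairs $z=(E,p)$, with the probability measure $\nu=\mu\times dp$. Each $z$ has a foot point $x$, a tangent plane $\Pi$, a mean curvature vector $H$ and an area element $J$. The map $z\mapsto(x,\Pi)$ is a submersion. Stationarity says that $\int_{\cI_x}JH\,d\nu=0$ on every fibre $\cI_x$.

Let $\cB$ be the set of triples $(z,z',e)$ such that $z,z'$ have the same foot point, $(\Pi,\Pi')\in\mathcal U$, and $e\in V$ is a unit vector. It carries the involution $(z,z',e)\mapsto(z',z,-e)$.

\begin{lem}\label{balance}
For a large constant $K_0$ there is a smooth positive measure $\varpi$ on $\cB$, invariant under the involution and with first marginal $\nu$, whose conditional measures satisfy $K_0\int e\,d\varpi_z=-J(z)H(z)$. Moreover, every normal field $u$ on $\cI_x$ satisfies
\begin{equation}\label{gap}
\int_{\cB_x}|P_V(u(z)-u(z'))|^2\,d\varpi\ge c\inf_{Y\in T_xM}\int_{\cI_x}|u-Y^\perp|^2\,d\nu .
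\end{equation}
\end{lem}

\begin{proof}
First take $\varpi_0=\phi(z)\phi(z')\,d\nu\,d\nu\,de$ fibrewise, with $\phi$ chosen to give the marginal $\nu$. For $R=0$ and uniform $\mu$, the function $\phi$ is constant. The linearized equation is the identity plus a compact Markov operator, for which $-1$ is not an eigenvalue by connectedness. So $\phi$ exists in general.

The form in \eqref{gap} is a positive multiplication operator minus a compact operator. Suppose it vanishes on $u$. For each unit vector $e$, any two planes in $e^\perp$ are joined by a chain of pairs in $\mathcal U$. Hence $e\cdot u(z)$ is the same for all $z$ with $\Pi\perp e$. This function of $e$ is linear on every subspace of dimension $n-2$, so it is linear. Thus $u=Y^\perp$, and \eqref{gap} follows.

Now put $\varpi=(1+K_0^{-1}e\cdot(u(z)-u(z')))\varpi_0$. The required moment condition is an equation for $u$ with the operator just considered. It has a smooth solution because $JH$ is orthogonal to the kernel.
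\end{proof}

\section{Construction of an immersed minimal surface}

\subsection{The approximate solution}
Let $N=K_0/\la+O(m)$ be a multiple of $m$. Divide the unit sphere into $N/m$ \emph{patches} of equal area and diameter at most $C\sqrt{m\la}$, each containing a disc of comparable radius. In each patch fix $m$ squares of side $c\sqrt\la$, so that all squares are at mutual distance at least $c\sqrt\la$.

Let $v$ be a frame of $M$ whose first three vectors span $E$. By Moser's lemma, the measures $\varpi_z$ over a patch are images of one fixed probability manifold of \emph{labels}, under maps that are smooth in $v$ and $p$. Divide the label space into $m$ strata of equal measure and diameter at most $Cm^{-c}$.

A random \emph{decorated sphere} is obtained as follows. Choose $v$ according to $\mu$, and a uniform point in each square. We call these points \emph{slots}. In each patch, assign the strata to the slots by a uniform permutation, and choose a uniform label in each stratum. Slot $j$ thereby receives a triple $(z_j,z_j',e_j)$ with law $\varpi$. For small $c_0$ the slots are $20\ell$ apart.

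Put $F_j=\la e_j$ and $\rho=\la^{1/2-\gamma}$. Let $G_\rho$ be $\frac1{2\pi}\log(\rho/r)$, smoothly cut off at radius $\rho$, so that $-\Delta G_\rho=\delta-\beta_\rho$. Remove the discs of radius $\ell$ about the slots, and take the normal graph of
\[
\xi=\sum_jF_jG_\rho(\cdot-z_j).
\]
The patches are independent, and by Lemma \ref{balance} the mean force cancels $H$. Hoeffding's inequality gives, with overwhelming probability,
\begin{equation}\label{xi}
|\xi|\lesssim\rho^2,\quad|\nabla^i\xi|\lesssim\la\ell^{-i}\ \ (i\ge1),\quad\Big|H+\sum_jF_j\beta_\rho(\cdot-z_j)\Big|\lesssim\la^\gam .
\end{equation}
Here and below $\la^\gam$ stands for $\la^{\gamma}$. The same bounds hold for derivatives in $v$. Define the \emph{centre} $x_j$ as the mean of the $j$-th boundary curve plus $\frac{F_j}{2\pi}\log(\varrho\ell/\la)$. The \emph{type} of the slot is the point of $\cB_{x_j}$ obtained from its triple.

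Partition $M$ into coarse boxes of size $\la^{3/4}$, and these into fine boxes of size $\la^{1+\gamma}$. Over each coarse box, partition $\cI_x$ into sets of size $\la^\gamma$. Partition $\cB_x$ into sets of that size which the involution permutes without fixed points. We require each of them, except near the boundary, to lie over a product of two sets in $\cI_x$. A \emph{cell} is the product of a fine box and one of the sets in $\cB_x$. By \eqref{xi} and a change of variables in $v$, the probability that a type lies in a given cell is its $\varpi$-measure, up to a relative error $O(\la^{1/4})$.

Take $P/2$ independent decorated spheres, each twice. For large $B$, the empirical distributions of one and two slots agree with their expectations at the resolution of the cells, up to an error $\la^{10}$. The same holds for the distribution of $v$ at resolution $\la^{10}$. Over each fine box there are at most $\la^{-C\gamma}$ cells. Passing surplus slots along a spanning tree of adjacent cells, we make each cell as large as its mirror image. This changes at most a fraction $\la^{1/8}$ of any cell. Every cell contains at least $\la^CP$ slots.

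Now match each cell to its mirror image by an independent uniform bijection. We write $j'$ for the mate of $j$.

We give the sets of patches and slots their normalized counting measures. Let $\mathsf I$ be the isometric inclusion of functions on patches into functions on slots. Let $\pi$ be the matching and $\bar\pi$ its expectation. Let $\mathsf P$ be the average over cells. Let $\mathsf P_0$ be the average over slots with the same coarse box and the same set in $\cI_x$. The next two lemmas are proved in the Appendix.

\begin{lem}\label{graph}
With probability tending to one, the following statements hold.

(a) $\|\mathsf I^*\chi(\pi-\bar\pi)\mathsf I\|_{\ell^2\to\ell^2}\le m^{-1/5}$ for every function $\chi$ on cells with $|\chi|\le1$.

(b) Any union of $r\le P^{9/10}$ intrinsic discs of radius $20L^2\sqrt h$ on the spheres contains at most $3r/2$ matched pairs.
\end{lem}

\begin{lem}\label{average}
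$\|(\mathsf P-\mathsf P_0)\mathsf I\|_{\ell^2\to\ell^2}\le m^{-c}$.
\end{lem}

We fix such a matching. We shall also use the following consequence of the submersion property. If two slots of one sphere are at distance comparable to $r\le\la^{1/4}$, the difference of their positions has density at most $Cr^{-n}$, on average over such pairs. We call this the \emph{pair bound}.

Let $\cS^\circ$ be the union of the perforated graphs, and let $\cS$ be obtained by filling in minimal discs. Integrals over $\cS$ are divided by $P$. We deform $\cS^\circ$ by $X+w$, where $X$ is a vector field on $M$ and $w$ is a normal field. We then join matched boundary curves by the annuli of Lemma \ref{fill}.

For $Y=(X,w,Z)$, with $Z$ a Killing field, let $\cH(Y)$ be the mean curvature measure of the resulting surface minus $Z^\perp1_{\cS^\circ}$, projected to the normal bundle of $\cS^\circ$. If $\cH(Y)=0$, then testing the first variation with $Z$ gives $Z=0$. The surface is then $C^1$ and minimal, hence smooth.

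All H\"older norms are scaled to length $\ell$. We put
\[
\|Y\|=\|X\|_{C^1}+\|\nabla^2X\|_{C^{9}_\ell}+\la^{-1}\|w\|_{C^{10,1/2}_\ell}+|Z|.
\]
A \emph{source} $f$ consists of a normal field on $\cS^\circ$, measured in $C^{8,1/2}_\ell$, and of measures on the circles. The densities of the latter with respect to $\la\,d\theta$ are measured in $C^{9,1/2}$. We may also cut out further well separated $\ell$-discs and refill them by minimal discs. This changes nothing below, and it allows sources on their boundaries.

Matched centres differ by $O(\la^{1+\gamma})$, so the force given by \eqref{law} is $F_j+O(\la^{1+\gamma})$. Lemma \ref{fill} and \eqref{xi} give
\begin{equation}\label{error}
\|\cH(0)\|\lesssim\la^\gamma,\qquad\|D\cH(Y)-\cD\|\lesssim\|Y\|+\la^{1/5},\qquad \cD:=D\cH(0).
\end{equation}
Extend $w$ harmonically over the discs, and let $\bar w_j$ be its mean on the $j$-th circle. Differentiating \eqref{law}, we get
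\begin{equation}\label{model}
\cD w=(\Delta-\mathcal K)w+O(\la^{1/5}\|w\|),\qquad \mathcal Kw=\sum_j\mathsf S_j(\bar w_j-\bar w_{j'})\,\beta_j .
\end{equation}
Here $\beta_j$ is the uniform probability measure on the circle. The matrix $\mathsf S_j=\mathsf S_{j'}$ is symmetric and comparable to $L^{-1}P_{V_j}$. The error at a point involves $w$ only near that point and across an adjacent neck.

\subsection{The linear theory}
On a single sphere, let $\mathcal M_0w=-\Delta w+\sum_j\mathsf S_j\bar w_j\beta_j$. By the stratification, the mean of $P_{V_j}$ over each patch is uniformly positive on the normal space. Hence $\mathcal M_0\ge c(-\Delta+h^{-1})$.

An energy estimate with exponential weights now gives the following. If $\sigma$ is a measure of total variation one on a patch, then the mean of $\mathcal M_0^{-1}\sigma$ on an $\ell$-circle at distance $d$ is at most
\begin{equation}\label{green}
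C\log L\;e^{-cd/\sqrt h}.
\end{equation}
Testing the equation with a constant vector gives
\begin{equation}\label{conserve}
\sum_j\mathsf S_j\big(\overline{\mathcal M_0^{-1}\sigma}\big)_j=\int d\sigma+O(\sqrt\la).
\end{equation}

Let $\mathsf G$ be the operator on patch functions with kernel $C\frac mL\log L\,e^{-cd/\sqrt h}$ on each sphere. Its norm on every $\ell^p$ is at most $C\log L$. Put $\mathsf A=\mathsf I^*\pi\mathsf I$ and $\cE(w)=\|\nabla w\|_2^2+\langle\mathcal Kw,w\rangle$.

\begin{lem}\label{korn}
For every normal field $w\in H^1(\cS)$ there is a vector field $U$ on $M$, smooth at scale $\sqrt h$, such that
\[
\|w-U^\perp\|_2+\sqrt h\,\|\nabla U\|_2\le C\sqrt{h\,\cE(w)}+\la^{\gamma/2}\|w\|_2 .
\]
\end{lem}

\begin{proof}
{\bf Step 1:} Comparison with a field which is constant on coarse boxes.

Let $u$ be the patch means of $w$, and let $\bar u=\mathsf P_0\mathsf Iu$. Replacing $\bar w_j$ by $u$ costs $C\sqrt{m\la}\,\|\nabla w\|_2$. By Lemmas \ref{graph}(a) and \ref{average},
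\[
\|P_V(1-\pi)\mathsf Iu\|^2=2\big(\|P_V\mathsf Iu\|^2-\|P_V\bar u\|^2\big)+\int|P_V(\bar u(z)-\bar u(z'))|^2d\varpi+o(1)\|u\|^2 .
\]
By the stratification, the bracket is at least $c\|\mathsf Iu-\bar u\|^2-o(1)\|u\|^2$. On each coarse box let $U_0$ be the vector whose normal part best approximates $\bar u$. Put $\eta=\|\mathsf Iu-U_0^\perp\|$. Then \eqref{gap} gives $\eta^2\le Ch\cE(w)+o(1)\|w\|_2^2$.

Apply this on each ball $\Omega$ of a cover at scale $\sqrt h$ to a cutoff times $w-y^\perp$, with $y$ constant. The cutoff is almost constant on patches and across necks. Summing over the balls, we obtain
\begin{equation}\label{step1}
\eta^2\le Ch\cE(w)+o(1)\sum_\Omega\inf_y\|w-y^\perp\|^2_{L^2(2\Omega)}+O(\la^{2\gamma})\|w\|_2^2 .
\end{equation}

{\bf Step 2:} Regularity of $U_0$.

Compare two slots of one sphere whose positions $x$ and $x+t$ are about $\sqrt h$ apart. The normal spaces of the planes containing $t$ span $t^\perp$. So the mean of $|P_{t^\perp}(U_0(x+t)-U_0(x))|^2$ is at most $C(\eta^2+h\cE(w))$, up to the last term of \eqref{step1}.

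On cubes of side $\la^{3/8}$ we may freeze the law of $t$, since this changes $t$ by much less than a coarse box. The pair bound gives
\[
\mathbb E\,|1-e^{i\zeta\cdot t}|^2P_{t^\perp}\ge c\min(1,h|\zeta|^2).
\]
Let $U$ be the mollification of $U_0$ at scale $\sqrt h$. By Plancherel's theorem, $\|U_0-U\|_2^2+h\|\nabla U\|_2^2$ obeys the same bound. So does the sum in \eqref{step1}, which can therefore be absorbed.
\end{proof}

\begin{thm}\label{inverse}
The operator $\cD$ has a right inverse of norm $\la^{-o(1)}$. Consequently $\cH(Y)=0$ has a solution with $\|Y\|\lesssim\la^\gamma$.
\end{thm}

\begin{proof}
Fix $0<\epsilon<\gamma/(10n)$ and put $s=\la^{1/2-\epsilon}$. Let $\|\cdot\|_*$ be the supremum of the $L^2$-means over ambient balls of radius $s$. For a source $f$, let $[f]$ be this norm of the function which assigns to a patch the norm of $f$ there.

{\bf Step 1:} The ambient part.

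The source $\cD(X,0,Z)$ is locally bounded by the local norm $|(X,Z)|$, because $X$ changes each force by $O(\la|\nabla X|)$. Let $\mathsf N(x)>0$ be the mean normal projection of the spheres through $x$. For a vector field $U$ which is smooth at scale $\sqrt h$, we claim that
\begin{equation}\label{macro}
|\langle\cD(X,0,Z),U\rangle+\langle\mathcal AX+\mathsf NZ,U\rangle|\lesssim\int_M\big(\sqrt\la|\nabla U|+\la^\gamma|U|\big)|(X,Z)| ,
\end{equation}
with local suprema on the right.

Indeed, by Lemma \ref{fill}(a) the mean curvature measure is that of the filled spheres, plus pairs of opposite forces, plus the terms $E_\pm$. The derivatives of the last two contributions are bounded by the right side. The first contribution gives the second variation of $\cS$. Its integrand is bilinear in the $1$-jets of $X$ and $U$ and depends only on the tangent plane. By \eqref{xi} and a change of variables in $v$, the distribution of tangent planes of $\cS$ differs from that of the spheres by $O(\sqrt\la)$ in density. This proves \eqref{macro}.

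Push $f$ forward to $M$, mollify it at scale $\ell$, and call the result $\bar f$. By Lemma \ref{stat} we can solve $\mathcal AX+\mathsf NZ=-\bar f$. Put $f_1=f-\cD(X,0,Z)$ and $q=[f]+\la^\gamma\|f\|$. Elliptic estimates, which lose only logarithms, and \eqref{macro} give
\[
\|(X,0,Z)\|+\|f_1\|\lesssim\|f\|,\qquad[f_1]\lesssim q .
\]
They also give, for $U$ supported in an $s$-ball,
\begin{equation}\label{orth}
|\langle f_1,U\rangle|\lesssim q\,s^{n/2}\big(\sqrt\la\|\nabla U\|_2+\la^\gamma\|U\|_2\big).
\end{equation}

{\bf Step 2:} An $L^2$ estimate.

Solve the coercive equation $(\Delta-\mathcal K-s^{-2}1_{\cS^\circ})w=f_1$. Test it with $\psi^2w$, where $\psi$ is a smoothing of $e^{-c\,{\rm dist}(\cdot,x_0)/s}$ and $c$ is small. This gives
\[
\cE(\psi w)+s^{-2}\|\psi w\|_2^2\le C|\langle\psi f_1,\psi w\rangle| .
\]
Apply Lemma \ref{korn} to $\psi w$. Use \eqref{orth} for the ambient part and $[f_1]\lesssim q$ for the rest. The right side is then $O(q\sqrt\la\,s^{n/2})$ times the square root of the left side. Hence
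\begin{equation}\label{L2}
\|w\|_*\lesssim s\sqrt\la\,q=\la^\epsilon s^2q .
\end{equation}

{\bf Step 3:} A pointwise estimate.

Let $u$ be the maximum of $|\bar w_j|$ on each patch. By \eqref{green},
\[
u\le\mathsf G\mathsf Au+O(\la\|f_1\|).
\]
By Lemmas \ref{graph}(a) and \ref{average}, $\mathsf A=\mathsf A_0+\mathsf A_1$. Here $\mathsf A_0\ge0$ is at most $C$ times the average over all slots in a coarse box, and $\|\mathsf A_1\|_{\ell^2\to\ell^2}\le L^{-c}$. Interpolation with $\ell^\infty$ gives $\|\mathsf A_1\|_{\ell^p\to\ell^p}\le CL^{-c/p}$.

On functions of the coarse boxes, the pair bound shows that $\mathsf G$ has kernel $O(h^{-1}d^{2-n}e^{-cd/\sqrt h})$. There is also a diagonal term of norm $C\log L/L$, which we treat like $\mathsf A_1$. The $n$-th power of this kernel is $O(h^{-n/2}e^{-cd/\sqrt h})$. Iterating the inequality $n$ times, we get
\[
\|u\|_p\le O\big(\la^{-n\epsilon/2}\|w\|_*+\la\|f_1\|\big)+L^{-c/p}(\log L)^C\|u\|_p .
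\]
The last term is absorbed for each fixed $p$. Since $\|u\|_\infty\le(PN)^{1/p}\|u\|_p$ and $p$ is arbitrary, \eqref{green} and the Schauder estimates give
\begin{equation}\label{sup}
\|w\|\lesssim\la^{-(n/2+1)\epsilon}[f]+\|f\| .
\end{equation}

{\bf Step 4:} Iteration.

By \eqref{model}, the remainder $f_2=f-\cD(X,w,Z)$ equals $-s^{-2}w1_{\cS^\circ}+O(\la^{1/5}\|w\|)$. From \eqref{L2}, \eqref{sup} and local elliptic estimates,
\[
[f_2]+\la^{n\epsilon}\|f_2\|\lesssim\la^\epsilon\big([f]+\la^{n\epsilon}\|f\|\big).
\]
A Neumann series gives a right inverse of norm $O(\la^{-n\epsilon})$, and $\epsilon$ was arbitrary. The last assertion follows from \eqref{error} and the contraction principle.
\end{proof}

\section{Existence of embedded minimal surfaces}

Let $\Sigma$ be the immersed minimal surface given by Theorem \ref{inverse}. From now on we measure deformations from $\Sigma$, and $\cD$ is the linearization there. Formula \eqref{model} remains true with error $O(\la^\gamma)$. We call a quantity \emph{negligible} if it is at most $\la^{-C}/P$.

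Now $\cD(X,w,0)$ is the Jacobi operator applied to $u=X^\perp+w$, extended over the annuli as a Jacobi field. Since $\cD$ is onto, all Jacobi fields of $\Sigma$ come from Killing fields. We fix the right inverse $\cR$ as follows. Take $u$ orthogonal to the Killing fields. Let $X(x)$ be the value at $x$ of the affine vector field whose normal part best approximates $u$ in $L^2$, with a smooth weight on the $\ell$-ball about $x$. Put $w=u-X^\perp$. Taylor's formula shows that still $\|\cR\|\lesssim1$.

The map $f\mapsto u$ is symmetric, and one sphere has negligible weight in these averages. Hence a bounded source on one sphere produces a negligible $X$. Moreover,
\begin{equation}\label{left}
\cR\cD w-w\ \text{ is negligible, if $w$ is bounded and supported on one sphere.}
\end{equation}

\subsection{Spreading of Green's functions}
A \emph{probe} is a linear functional $\Lambda$ with $|\Lambda(Y)|\lesssim\la\|Y\|$ and the following property. Its action on $w$ is integration against a measure of total variation at most $C$ on at most $C$ patches, up to a functional of norm $O(\la^{1+\gamma/2})$ on these patches. The model example is the relative displacement of two points at distance $O(\la)$.

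We call the probe \emph{sharp} if on some sphere this measure is a sum of two parts. The first is supported in a set of the size of a patch and has integral of length at least $c$. The second has total variation at most $L^{-1/2}$.

Put $\phi=\Lambda\circ\cR$. For a patch $Q$, let $|\phi|_Q$ be $\la^{-1}$ times the norm of $\phi$ on sources near $Q$. Then
\begin{equation}\label{l1}
\sum_Q|\phi|_Q\lesssim1 .
\end{equation}
Let $\bar\phi(z)$ be the vector $\zeta\mapsto\phi(\zeta\beta_z)$, where $\beta_z$ is the uniform measure on the $\ell$-circle about $z$. Here $z$ is either a slot or a \emph{free} point, that is, a point at distance at least $3\ell$ from all slots.

\begin{lem}\label{spread}
(a) Every probe satisfies $|\bar\phi|\le L^{1/3}$.

(b) If the probe is sharp and $P^{-4/5}\le t\le\la^{\gamma/10}$, then the free points with $|\bar\phi|\ge ct$ have total area $\gtrsim\la/t$.
\end{lem}

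\begin{proof}
{\bf Step 1:} The transfer equation.

Put $a_j=|P_{V_j}\bar\phi_j|+\la^{\gamma/2}|\phi|_{Q(j)}$. Insert $w=\mathcal M_0^{-1}f$, with $f$ supported near one patch, into \eqref{left}. By \eqref{model} and \eqref{green} we get, up to negligible terms,
\begin{align}
|\phi|_Q&\lesssim\sum_ie^{-cd(Q,i)/\sqrt h}a_{i'}+e^{-cd(Q,\Lambda)/\sqrt h},\label{crude}\\
\bar\phi_j&=\sum_iT_{ji}\bar\phi_{i'}+g_j+O\Big(\la^{\gamma/2}\sum_ie^{-cd(j,i)/\sqrt h}a_{i'}\Big).\label{transfer}
\end{align}
The sums run over the slots of the same sphere, and $d(Q,\Lambda)$ is the distance to the support of the probe. The matrix $T_{ji}$ is the $j$-th mean of $\mathcal M_0^{-1}\mathsf S_i\beta_i$. The term $g_j$ is the response to the probe, and it is bounded by \eqref{green}. We call $a_{i'}$ the \emph{input} at $i$.

We need three properties of $T$.
\begin{itemize}
\item[(i)] Its row and column sums are at most $C\log L$, by \eqref{green}.
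\item[(ii)] $\sum_j|P_{V_j}T_{ji}\zeta|\ge c|P_{V_i}\zeta|$, by \eqref{conserve}.
\item[(iii)] $\sum_i|T_{ji}-T_{ki}|\le L^{-1/5}$ if $j$ and $k$ lie in one patch.
\end{itemize}
For (iii), cut off the logarithmic potential of $\beta_j-\beta_k$ at radius $\sqrt h$. This leaves sources of total mass at most $C\sqrt{m/L}\,\log L$, to which we apply \eqref{green}.

The patch maxima $u$ of $a$ satisfy $u\le\mathsf G\mathsf Au+g'$, where $g'$ is bounded by \eqref{green}. We use unnormalized $\ell^2$ norms. By \eqref{l1} and the size of the cells, $\|\bar\pi\mathsf Iu\|_2\le\la^{-C}P^{-1/2}$. Lemma \ref{graph}(a) therefore gives $\|u\|_2\le C\sqrt{L/m}\,\log L$. Since \eqref{transfer} also holds at free points, (a) follows.

{\bf Step 2:} A lower bound for the distribution function.

Let $\mathsf n(t)=\#\{j:a_j\ge t\}$, so that $\mathsf n(t)\lesssim1/t$. Fix a small $\epsilon>0$ and $t_1\in[P^{-4/5},\la^{\gamma/10}]$. Let $t$ maximize $t^{1-\epsilon}\mathsf n(t)$ on $[t_1,\infty)$. We claim that $t\le L^{20}t_1$.

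Suppose not. Then
\begin{equation}\label{weak}
\mathsf n(\theta t)\le\theta^{\epsilon-1}\mathsf n(t)\qquad\text{for }\theta\ge L^{-20}.
\end{equation}
In \eqref{crude} and \eqref{transfer} we may ignore slots beyond the distance $R_0=L^2\sqrt h$. A disc of this radius contains at most $CL^5$ slots. So we may also ignore values below $L^{-20}t$.

By sharpness and \eqref{conserve}, $\sum|P_{V_j}g_j|\ge cL$ on one such disc. With (i) and \eqref{weak}, this gives $t\,\mathsf n(t)\ge L^{9/10}$. By (a) we then have $\mathsf n(t)\ge L^{1/2}$.

At least $\frac34\mathsf n(t)$ slots satisfy $|P_{V_j}\bar\phi_j|\ge t/2$. Indeed, by \eqref{crude}, any other slot counted by $\mathsf n(t)$ is within $R_0$ of an input larger than $\la^{-\gamma/3}t$, or of the probe. The second case requires $t\le\la^{\gamma/3}$. In both cases there are $o(\mathsf n(t))$ such slots.

Put $t'=L^{-1/100}t$ and $W=\{j:a_j\ge t'\}$. Consider a slot of $W$ which is not within $R_0$ of the probe or of an input larger than $L^{1/8}t'$. By (iii) and the stratification, its patch contains $cm$ slots with $a\ge ct'$. Hence $W$ and the probe are covered by $r$ discs of radius $2R_0$, where
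\[
r\le C\big(1+\mathsf n(L^{1/8}t')+\mathsf n(ct')/m\big)=o(\mathsf n(t)).
\]

Call $j\in W$ \emph{crowded} if $j'$ is within $2R_0$ of $W$, of the probe, or of the mate of another slot of $W$. Suppose there are $x$ crowded slots. Their mates are covered by enlargements of the $r$ discs, together with enlargements of at most $x/2$ disjoint discs each containing two mates. Lemma \ref{graph}(b) shows first that at most $3r/2$ pairs lie in $W$, and then that $x-\frac32r\le\frac32(r+x/2)$. Thus $x=o(\mathsf n(t))$.

So at least $\mathsf n(t)/2$ slots with $|P_{V_j}\bar\phi_j|\ge t/2$ are not crowded. Near the mate of such a slot, all values and all other inputs are below $t'$. We apply (ii) to the one large input and (i) to the others, and sum. By \eqref{weak},
\[
c\,t\,\mathsf n(t)\le C\log L\sum_{L^{-20}t\le a_j<t'}a_j\le C_\epsilon\log L\;L^{-\epsilon/100}\,t\,\mathsf n(t).
\]
This is impossible for small $\la$, which proves the claim.

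By sharpness some $a_j$ is at least $L^{-10}$, so the maximum of $t^{1-\epsilon}\mathsf n(t)$ is $\gtrsim1$. The claim gives $\mathsf n(t_1)\gtrsim t_1^{\epsilon-1}$. As $\epsilon$ is arbitrary, $\mathsf n(t_1)\gtrsim1/t_1$.

{\bf Step 3:} From slots to free points.

By \eqref{l1}, for most slots with $a_j\ge t$ we have $|\phi|_Q\lesssim t$ on all patches which are near $j$ or joined to such a patch by a neck. By \eqref{model} and \eqref{left}, $\phi$ is harmonic around such a slot, up to $O(\la^{\gamma}t)$. Its means on concentric circles are therefore affine in $\log r$, up to this error. The mean at radius $\ell$ is at least $t/2$. So the mean is at least $ct$ at one of the radii $4\ell$, $5\ell$. Interior estimates now give a set of free points of area $\gtrsim\la$ on which $|\bar\phi|\ge ct$.
\end{proof}

\subsection{Switches}
Put
\[
a=\la^{1+\gamma/2},\qquad p=\la^{\gamma/10},\qquad\kappa=p^{2/3}.
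\]
A \emph{contact} is a pair $e=(z_-,z_+)$ of free points of $\cS$ with tangent planes in $\mathcal U$ and
\[
aL/2\le|P_V(z_+-z_-)|\le|z_+-z_-|\le aL .
\]
Passing from $\cS$ to $\Sigma$ changes the offset $d_e$ by only $O(\la^{1+\gamma})$. We give the contacts the product of the area measures, normalized so that both marginals are comparable to ${\rm area}/\la$. This is possible by the equidistribution in Section 3.1. Given $z_-$, the direction of $d_e$ has bounded density on the normal sphere, and any single patch has negligible probability of containing $z_+$.

Write
\[
\beta_e=\beta_--\beta_+,\qquad\delta_eY=P_V(\bar Y_+-\bar Y_-),\qquad\Gamma_{ee'}F=-\delta_e\cR(F\beta_{e'}).
\]
For a probe, put $\phi(e)F=\phi(F\beta_e)$. Each $\delta_e$ is a probe, so $|\Gamma_{ee'}|\le CL^{1/3}$. The matrix $\Gamma$ is symmetric up to negligible terms. Let $\mathsf F_e$ be the function defined by \eqref{law} for the planes of $e$. Its Lipschitz constant is at most $C/L$. Hence there is a solution
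\[
F^0_e=\mathsf F_e(d_e+\Gamma_{ee}F_e^0),
\]
with $|F^0_e|$ comparable to $a$ and with direction within $o(1)$ of that of $d_e$.

For two patches $Q,Q'$, let $|Y|_{Q,Q'}$ be the $C^3_\ell$-norm of $w$ near them and across their necks, plus $\la$ times the local $C^2$-norm of $X$.

\begin{lem}\label{switch}
There is a set of contacts, called switches, whose discs are well separated and which has the following properties.

(a) $\sum_{e'\ne e}|\Gamma_{ee'}|\lesssim\kappa$ for every switch $e$.

(b) For all $Q,Q'$ there is a set $\mathcal N$ of at most $C$ switches, containing those that meet $Q$ or $Q'$, such that $\sum_{e\notin\mathcal N}|\cR\beta_e|_{Q,Q'}\lesssim\kappa$.

(c) Let an $\mathbb R^{n-2}$-valued probe have all its unit components sharp. Let $P^{-4/5}\le t\le p^2$ and $\eta=p^{1/(15n)}$. Then there are vectors $v_1,\dots,v_{n-2}$ with $|v_i|\lesssim1$ and $|\det(v_i)|\gtrsim1$, and sets $W_i$ of $\gtrsim p\,\eta^{n}/t$ switches, such that
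\[
|\phi(e)F^0_e-ta\,v_i|\le\eta\,ta\qquad\text{for }e\in W_i .
\]
Statement (c) can be required for $P^C$ probes and values of $t$ simultaneously, where each probe may depend on at most $C$ switches.
\end{lem}

\begin{proof}
Take a Poisson process of contacts with intensity $p$. By \eqref{l1}, the function $e'\mapsto|\Gamma_{ee'}|$ has integral $O(1)$. The same holds for $e\mapsto|\cR\beta_e|_{Q,Q'}$, since this seminorm is bounded by a scaled $W^{8,1}$-norm, which is an average of scalar functionals.

For either function, the expected number of points where it exceeds $\kappa$ is $O(p^{1/3})$. Outside an event of probability less than any prescribed power of $\la$, there are at most $C$ such points. Chernoff's inequality shows that the sum over the other points is $O(\kappa)$. Now delete both $e$ and $e'$ whenever $|\Gamma_{ee'}|\ge\kappa$ or their discs are within $10\ell$ on one sphere. This gives (a) and (b).

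For (c), fix a unit covector $\zeta$. By Lemma \ref{spread}(b) and \eqref{l1}, there is a set of free points $z_-$ of area $\gtrsim\la/t$ on which $|\zeta\cdot\bar\phi|\ge ct$ and $|\bar\phi|\lesssim t$. Given $z_-$, the mean of $|\bar\phi(z_+)|$ is negligible, by \eqref{l1}. Hence the contacts with
\[
|\zeta\cdot\phi(e)F_e^0|\ge c\,ta,\qquad|\phi(e)F^0_e|\lesssim ta
\]
have measure $\gtrsim1/t$. For a subset of measure $\gtrsim\eta^n/t$, the vectors $\phi(e)F^0_e$ lie in one ball of radius $\eta ta$. Choosing $\zeta$ successively orthogonal to the vectors already found, we obtain the $v_i$.

With overwhelming probability each subset contains at least half its expected number of Poisson points. A given point conflicts with another one with probability $O(p^{1/3})$, and no point has more than $C$ conflicts. A union bound over families of disjoint conflicting pairs shows that most of the points survive, again with overwhelming probability. Finally, conditioning on $C$ points of a Poisson process does not change the law of the others.
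\end{proof}

For a word $b=(b_e)\in\{0,1\}^{\rm switches}$, we replace the two discs of $e$ by an annulus whenever $b_e=1$.

\begin{lem}\label{words}
For every word $b$ there is a closed minimal surface $\Sigma_b$ of this form. It is given by $Y_b=\cR(f-\sum_eF_e\beta_e)$, where
\[
F_e=b_eF_e^0+O(\kappa a),\qquad\|f\|\lesssim\la^\gamma .
\]
Let $\Delta^e$ denote the change caused by flipping $b_e$. Then for every $b$ and $e'$,
\begin{equation}\label{flip}
\sum_{e\ne e'}|\Delta^eF_{e'}|\lesssim\kappa a,\qquad\max_\pm\Big\|\sum_e\pm\Delta^ef\Big\|\lesssim\la^\gamma .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{fill}, the equation is
\[
\cD Y+\sum_eb_e\mathsf F_e(d_e+\delta_eY)\beta_e=\mathsf Q_b(Y).
\]
For $\|Y\|\lesssim\la^{\gamma/2}$ and $|\delta_eY|\le|d_e|/2$, the term $\mathsf Q_b$ is local. It has size $O(\la^\gamma)$ and Lipschitz constant $O(\la^{\gamma/2})$. We solve the equivalent system
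\begin{equation}\label{system}
F_e=b_e\mathsf F_e\Big(d_e+\delta_e\cR f+\sum_{e'}\Gamma_{ee'}F_{e'}\Big),\qquad f=\mathsf Q_b(Y).
\end{equation}
By Lemma \ref{switch}(a), this is a contraction in the norm $\max|F_e|+\la^{1-\gamma/4}\|f\|$. This gives the first assertion.

Let $A_1$ and $A_2$ be the left sides in \eqref{flip}, the first maximized over $e'$. Since $\cR$ is linear, $\max_\pm\|\sum\pm\Delta^eY\|\lesssim(a+A_1)/\la+A_2$. By choosing signs, this bounds the sum over $e$ of the absolute values of any fixed derivative or H\"older quotient of $\Delta^eY$. As $\mathsf Q_b$ is local, subtracting the systems \eqref{system} gives
\[
A_1\le L^{-1/2}A_1+O(\kappa a+\la A_2),\qquad A_2\lesssim\la^\gamma+\la^{\gamma/2}\big((a+A_1)/\la+A_2\big).
\]
This proves \eqref{flip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We choose $b$ uniformly at random and show that $\Sigma_b$ is embedded with probability tending to one.

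{\bf Step 1:} Localization.

The \emph{home} of a point of $\Sigma_b$ is its sphere, or both adjacent spheres if the point lies on an annulus. One perforated sphere together with all its annuli is embedded, since the annuli are embedded and lie in disjoint balls. So a double point consists of two points with disjoint homes.

Fix patches $Q,Q'$ and condition on the bits in the set $\mathcal N$ of Lemma \ref{switch}(b). Put $Y^0=-\sum_{\mathcal N}b_e\cR(F^0_e\beta_e)$. Then $|Y_b-Y^0|_{Q,Q'}\lesssim\kappa a$ for all remaining choices. Cover the part of the surface over $Q'$, including its annuli, by $\la^{-C}$ graphical charts of radius $ca$.

Fix a chart and a parameter point $x$ over $Q$ with disjoint home. We may assume that, for $Y^0$, the point $x$ lies over the chart and within distance $ca$ of it. Let $\Theta(b)\in\mathbb R^{n-2}$ be the vertical offset of $x$ from the chart in $\Sigma_b$. This is a smooth function of $Y_b$. Let $\Lambda$ be its derivative at $Y^0$.

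By Lemma \ref{fill}(b), $\Lambda$ is a probe, and the derivative varies by $O(\kappa)$ on the region in question. Translating the home of the chart vertically changes $\Theta$ by the same vector. So all unit components of $\Lambda$ are sharp.

{\bf Step 2:} The effect of one flip.

For $e'\in\mathcal N$, let $\mathsf T_{e'}$ be $b_{e'}$ times the derivative of $F^0_{e'}$ with respect to $d_{e'}$. Then $|\mathsf T_{e'}|\le C/L$. Put
\[
\Lambda^*=\Lambda-\sum_{e'\in\mathcal N}\phi(e')\mathsf T_{e'}\delta_{e'},\qquad\phi^*=\Lambda^*\circ\cR .
\]
By Lemma \ref{spread}(a), the added terms have total variation at most $CL^{-2/3}$. So $\Lambda^*$ is still sharp, and it depends on at most $C$ switches. We claim that for every $b$,
\begin{equation}\label{linear}
\sum_{e\notin\mathcal N}\big|\Delta^e\Theta-(2b_e-1)\phi^*(e)F^0_e\big|\lesssim\kappa^2a .
\end{equation}
Indeed, Lemma \ref{switch}(b) and \eqref{flip} give $\sum_{e\notin\mathcal N}|\Delta^eY|_{Q,Q'}\lesssim\kappa a$. So replacing $\Delta^e\Theta$ by $\Lambda(\Delta^eY)$ costs $O(\kappa^2a)$. The error in $F_e$ and the changes of the other forces outside $\mathcal N$ cost the same, because $\sum_{e\notin\mathcal N}|\phi(e)|\lesssim\kappa$. The changes of $f$ cost $O(\la^{1+\gamma})$, which is smaller. Finally, for $e'\in\mathcal N$, \eqref{system} gives
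\[
\Delta^eF_{e'}=(1-2b_e)\mathsf T_{e'}\Gamma_{e'e}F^0_e
\]
up to errors whose sum over $e$ is $O(\kappa^2a)$. This proves \eqref{linear}.

{\bf Step 3:} A small ball estimate.

Let $P^{-4/5}\le t\le p^2$, and let $K$ be an integer near $\eta^{-1/2}$. Take $v_i$ and $W_i$ from Lemma \ref{switch}(c) for $\Lambda^*$, and remove $\mathcal N$ from the $W_i$. Consider the random move which flips $K$ independent uniform elements of each $W_i$. It is reversible for the uniform measure on words. Except for a set of words of measure less than every power of $\la$, the proportion of ones in each $W_i$ is within $1/K$ of $1/2$.

Start from such a word. By \eqref{linear}, at each flip the proportion of $e\in W_i$ with error larger than $\eta ta$ is $O(\kappa^2p^{-1}\eta^{-n-1})$, which is less than $K^{-n-1}$. Hence, except with probability $CK^{-n}$, the move changes $\Theta$ by
\[
ta\Big(\sum_ik_iv_i+O(K^{-1})\Big),
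\]
where the $k_i$ are independent, almost symmetric random walks of length $K$.

So the probability of ending in $\{|\Theta|\le ta\}$ is $O(K^{-(n-2)/2})$. With probability at least $1/2$, the move changes $\Theta$ by only $O(\sqrt K\,ta)$. Reversibility gives
\[
\mathbb P(|\Theta|\le ta)\lesssim K^{-(n-2)/2}\,\mathbb P\big(|\Theta|\le\la^{-o(1)}\sqrt K\,ta\big)+P^{-n}.
\]
We iterate this a bounded number of times, from $t=P^{-3/4}$ up to $t=p^2$. The result is
\begin{equation}\label{ball}
\mathbb P\big(|\Theta|\le aP^{-3/4}\big)\le\la^{-C}P^{-3(n-2)/4}.
\end{equation}

{\bf Step 4:} Conclusion.

Let $x$ run over a net of mesh $caP^{-3/4}$ in $Q$ and its annuli. A double point forces the event in \eqref{ball} for some $Q,Q'$, some chart and some point of the net. There are at most $\la^{-C}P^2$ pairs of patches, and each net has at most $\la^{-C}P^{3/2}$ points. Therefore
\begin{equation}\label{count}
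\mathbb P(\Sigma_b\text{ is not embedded})\le\la^{-C}P^{\frac72-\frac{3(n-2)}4}\le\la^{-C}P^{-1/4},
\end{equation}
since $n\ge7$. The exponent $C$ is independent of $B$, so this tends to zero for large $B$.

Thus for all small $\la$ some $\Sigma_b$ is embedded. Each of its spheres carries at least $N$ necks. Two spheres are joined by a bounded number of necks, since their transversal near-contacts are uniformly isolated. So the area and the genus of every component tend to infinity as $\la\to0$.

The annuli have asymptotically the same area as the discs they replace. Hence the normalized area measures converge to the normalized projection of $J\nu$ to $M$. By Lemma \ref{stat}, this measure can be taken arbitrarily close to the normalized volume. A diagonal sequence completes the proof.
\end{proof}

\section{Appendix}

Here we prove the two lemmas on the matching. A patch has only $m\ll\log P$ slots, so the usual matrix concentration inequalities are not sufficient. We use a discrepancy argument in the spirit of Kahn--Szemer\'edi \cite{FKS}, together with the following result.

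\begin{lem}[{\cite[Lemma 3.3]{BL}}]\label{BL}
Let $A$ be a real symmetric matrix with zero diagonal whose rows have $\ell^1$-norm at most $d$. Suppose that $|1_S^TA1_T|\le\alpha\sqrt{|S||T|}$ for all disjoint $S,T$, where $\alpha\le d$. Then $\|A\|\le C\alpha(1+\log(d/\alpha))$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{graph}]
(a) In this proof $\mathfrak c$ denotes the union of a cell and its mirror image. For a nonempty set $U$ of patches, choose one slot in each patch, and let $k_{\mathfrak c}$ be the number chosen in $\mathfrak c$. Let $\mathsf h(U)$ be the minimum of $\sum k_{\mathfrak c}\log(e|\mathfrak c|/k_{\mathfrak c})$ over all such choices. Each nonzero term is at least $\frac12\log P$. Hence at most $e^{Cx}$ sets have $\mathsf h(U)\le x$. It follows that events of probability at most $e^{-C'\mathsf h(U)}$, with $C'$ large, can be excluded for all $U$ and all $S,T\subset U$ simultaneously.

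Let $w_{\mathfrak c}=\log(e/\theta_{\mathfrak c})$, where $\theta_{\mathfrak c}$ is the proportion of $\mathfrak c$ occupied by slots of $U$. Let $w_Q$ be the least value of $w_{\mathfrak c}$ among the slots of $Q\in U$. Put $U_W=\{Q\in U:w_Q\le2W\}$. On cells with $w_{\mathfrak c}\le2W$, the sets $U$ and $U_W$ have the same slots. Choosing the minimizing slots and using the concavity of the logarithm, we get
\begin{equation}\label{entropy}
\mathsf h(U_W)\le\sum_{Q\in U_W}(w_Q+\log m).
\end{equation}

Let $U=S\cup T$ and $W_0=10\log m$. First consider the cells with $w_{\mathfrak c}\le2W_0$. There are at most $|U|$ of them. Hoeffding's inequality for sampling without replacement, a union bound over signs, and \eqref{entropy} apply. They show that the absolute deviations of the numbers of pairs from $S$ to $T$ have sum at most $C\sqrt{m\log m}\,|U|$ over these cells.

Next consider the cells with $W\le w_{\mathfrak c}\le2W$, for dyadic $W\ge W_0$. A slot there is matched into $U$ with probability at most $Ce^{-W}$. By Chernoff's inequality, the number of such pairs is at most $C\mathsf h(U_W)/W+Cm|U|e^{-W/2}$. By \eqref{entropy}, the sum over $W$ is at most $C|U|$. The same bound holds for the expectation.

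Thus $A=m\,\mathsf I^*\chi(\pi-\bar\pi)\mathsf I$ satisfies
\[
|1_S^TA1_T|\le\min\big\{C\sqrt{m\log m}\,(|S|+|T|),\ 2m|S|,\ 2m|T|\big\}\le Cm^{3/4}\log m\,\sqrt{|S||T|}.
\]
Lemma \ref{BL}, applied to the symmetric dilation of $A$, gives (a).

(b) After a slight enlargement, the discs may be taken from a fixed family of at most $P/\la$ discs. Any $r$ of them contain at most $rL^6$ slots. They contain more than $3r/2$ matched pairs with probability at most $(\la^{-C}r/P)^{3r/2}$. Summing over all choices gives
\[
\sum_{r\le P^{9/10}}\big(\la^{-C}\sqrt{r/P}\big)^r\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
The reassigned slots change $\mathsf P$ by a positive power of $\la$. By the stratification, each patch has at most $m^{1-c}$ slots in cells near the boundary of $\cB$. We may therefore ignore both. We must show that $\|\mathsf I^*\psi\|\le m^{-c}\|\psi\|$ for functions $\psi$ on cells with $\mathsf P_0\psi=0$.

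Up to a negligible sampling error, $\|\mathsf I^*\psi\|^2$ is at most $C\|\psi\|^2/m$ plus the largest correlation $|\mathbb E\,\psi(j)\psi(k)|$ between distinct slots of a patch of one decorated sphere. Write $\psi=\psi_1+\psi_2$, where $\psi_2$ is the mean of $\psi$ over the positions in a coarse box. It suffices to treat the two parts separately.

The function $\psi_2$ has mean zero over the labels. A centre lies in the same coarse box as its slot, except with probability $O(\la^{1/4-2\gamma})$. Given the positions, the two labels are uniform in two distinct random strata. So the correlation is at most $C\|\psi_2\|^2/m$.

For $\psi_1$, divide the square of slot $k$ into squares of side $\la^{3/5}$, and resample the slot within its small square. By \eqref{xi}, this moves $x_j$ by $O(\la^{11/10})$, which is much less than a fine box. Up to the same error, it moves $x_k$ linearly along its tangent plane $\Pi$. The remaining data change by much less than $\la^\gamma$. Thus, up to a positive power of $\la$, we may replace $\psi_1(k)$ by its average over a parallelogram of size $\la^{3/5}$ in $\Pi$.

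Now take the Fourier transform in the position variable. Since $\psi_1$ has mean zero on coarse boxes, only a fraction $\la^c$ of its norm lies at frequencies $|\zeta|\le\la^{-2/3}$. Within a cell, $\Pi$ has bounded density on a set of size $\la^\gamma$. So the projection of $\zeta$ to $\Pi$ has length at least $\la^{2\gamma}|\zeta|$, except with probability $C\la^\gamma$. At the remaining frequencies the average therefore gains a factor $\la^{1/15-2\gamma}$. Hence the correlation is at most $\la^c\|\psi_1\|^2$.
\end{proof}

\end{document}
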